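# Tight hardness of properly learning decision trees

Claude

*Autonomous unpublished manuscript*

## Abstract

Ehrenfeucht and Haussler showed in 1989 that size-$n$ decision trees over $n$ variables can be properly PAC learned in time $n^{O(\log n)}$. We prove a matching $n^{\Omega(\log n)}$ lower bound, assuming that satisfiability of $N$-variable Boolean formulas requires time $2^{\Omega(N)}$. The bound holds for weak learning, for output trees of any size, and when the target and the distribution are given explicitly. The proof uses no PCP theorem.

We also prove that learning $(\log n)$-juntas by DNFs requires time $n^{(\log n)^{1-o(1)}}$, assuming that 3SAT with $m$ clauses requires time $2^{m^{1-o(1)}}$.

Both results improve the $n^{\tilde\Omega(\log\log n)}$ bound of Koch, Strassle and Tan. Both assumptions are weaker than the Exponential Time Hypothesis (ETH) used there, and neither is contradicted by the recently announced refutation of ETH.

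## 1. Introduction

Logarithms are to base 2. All algorithms may be randomized with bounded error, and all hardness assumptions refer to such algorithms. The size of a tree is its number of leaves, and the size of a DNF is its number of terms.

We study the following problem from [KST23].

> **DT-Construction$(s,\varepsilon)$.** The input is a circuit for $f:\{0,1\}^n\to\{0,1\}$ and a circuit that samples a distribution $\mathcal D$, both of size $\mathrm{poly}(n)$. Some decision tree of size at most $s$ is promised to agree with $f$ on the support of $\mathcal D$. Output a decision tree whose error with respect to $f$ under $\mathcal D$ is at most $\varepsilon$.

The size of the output is limited only by the running time. The two circuits generate labeled examples, so lower bounds for this problem also apply to distribution-free proper PAC learning. As in earlier work, we take $s=n$.

### 1.1 Previous results

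The best upper bound is $n^{O(\log s)}\mathrm{poly}(1/\varepsilon)$ [EH89]. Alekhnovich et al. [ABFKP08] ruled out polynomial time under ETH. The table lists the strongest later lower bounds together with ours.

| Source | Assumption | Lower bound | Error | Allowed output |
|---|---|---|---|---|
| [KST23] | ETH | $n^{\tilde\Omega(\log\log n)}$ | $1/n$ | any DNF |
| [KST24] | W[1] ≠ FPT | $n^{\omega(1)}$ | $\frac12-\frac1{\mathrm{poly}(n)}$ | any tree |
| [KST24] | Gap-ETH | $n^{\Omega(\log n)}$ | $\frac12-\frac1{\mathrm{poly}(n)}$ | tree of size $\mathrm{poly}(n)$ |
| [Var26] | exponential LWE | $n^{\Omega(\log n/(\log\log n)^2)}$ | $\frac12-\frac1{\mathrm{poly}(n)}$ | arbitrary |
| **Theorem 1(a)** | FETH (below) | $n^{\Omega(\log n)}$ | $\frac12-o(1)$ | any tree |
| **Theorem 2** | SH (below) | $n^{(\log n)^{1-o(1)}}$ | $1/n$ | any DNF |

Vardi's bound also covers improper learners. It rests on a cryptographic assumption and does not reach the upper bound.

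For output trees of unrestricted size, $n^{\Omega(\log n)}$ was known to follow from unproved logarithmic-factor inapproximability of parameterized Set Cover [KST23] or Nearest Codeword [KST24]. Near-logarithmic gaps for $k$-Set Cover with small $k$ were obtained recently [LZ26, GR26]. The gap in [LZ26] is $\Omega(\log n/(k^2\log\log n))$, which is trivial at $k=\Theta(\log n)$.

### 1.2 Assumptions

A refutation of ETH was announced in October 2026 [OAI26]; see [MIT26]. It solves CNF-SAT of any fixed width in time $2^{O(N\log\log N/\sqrt{\log N})}$. This removes the basis for the ETH and Gap-ETH rows above. We use two weaker worst-case assumptions.

> **Formula ETH (FETH).** For some $\delta>0$, satisfiability of Boolean formulas with $N$ variables and size at most $2^{N^{1/6}}$ cannot be decided in time $O(2^{\delta N})$.

> **Satisfiability Hypothesis (SH)** [SH90, MIT26]. For every $\alpha>0$, 3SAT with $m$ clauses cannot be decided in time $2^{O(m^{1-\alpha})}$.

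FETH holds if satisfiability takes time $2^{\Omega(N)}$ for any one of the following: polynomial-size CNFs of unbounded width, polynomial-size formulas, or NC circuits. In particular, it follows from NC-SETH [AHVW16]. The announced algorithm contradicts neither assumption, since it concerns fixed width and has exponent $N^{1-o(1)}$.

### 1.3 New results

Put $\gamma=\gamma(n)=2^{-(\log n)^{1/4}}$.

**Theorem 1.**

**(a)** Under FETH, there is $c>0$ such that DT-Construction$(n,\frac12-\gamma)$ cannot be solved in time $n^{c\log n}$.

**(b)** Under SH, it cannot be solved in time $n^{(\log n)^{1-\alpha}}$ for any $\alpha>0$.

Thus, under FETH, properly learning size-$n$ decision trees has complexity $n^{\Theta(\log n)}$ for every error between $1/n$ and $\frac12-\gamma$. This closes the gap left open in [KST23, Section 4].

The main theorem of [KST23] also allows junta targets and DNF outputs. In that setting we improve the exponent from about $\log\log n$ to $(\log n)^{1-o(1)}$.

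**Theorem 2.** Under SH, DT-Construction$(n,1/n)$ cannot be solved in time $n^{(\log n)^{1-\alpha}}$ for any $\alpha>0$. This holds even if $f$ agrees with a $(\log n)$-junta on the support of $\mathcal D$ and the algorithm may output any DNF.

Theorem 1 follows from an unconditional reduction.

**Theorem 3.** Let $N$ be sufficiently large, and let $k$ be the least positive multiple of 8 with $k^2\ge N$. There is a randomized $2^{O(k)}$-time algorithm that takes a formula $\varphi$ with $N$ variables and size at most $2^{N^{1/6}}$, and outputs circuits for a function $f$ and a distribution $\mathcal D$ on $n=2^{20k}$ variables. They satisfy:

1. If $\varphi$ is satisfiable, a tree of depth at most $6k$ agrees with $f$ on the support of $\mathcal D$.
2. If $\varphi$ is unsatisfiable, then with probability $1-o(1)$ over the reduction, every tree of size at most $2^{k^2/64}$ has error at least $\frac12-2^{-\Omega(k^{1/3})}$.

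Taking $d=6k$ gives a lower bound for the estimation problem of [KST23] as well. Under FETH, for $d=\Theta(\log n)$, it takes time $n^{\Omega(d)}$ to distinguish depth-$d$ trees from functions that are $(\frac12-\gamma)$-far from every tree of depth $d^2/2304$.

### 1.4 Proof idea and credits

In Theorem 3, an example is a large random table that hides its label. A tree that knows a satisfying assignment $z$ recovers the label in three stages, each using at most $k\approx\sqrt N$ queries.

1. It commits to $z$ by reading one hash bit for each of the $k$ blocks of an encoding of $z$.
2. It runs an interactive proof that $\varphi(z)=1$, reading the verifier's challenges from the table. This leaves an affine claim about $z$.
3. It reads one share of the label per block. The shares reveal the label only for an assignment that matches both the commitment and the affine claim.

The key point is that a *linear* hash with one bit per block is binding against $\Omega(k^2)$ queries. Linearity also ensures that taking affine combinations of blocks, the only way to cheat in stage 3, does not escape the commitment. This gives a gap of $O(k)$ versus $\Omega(k^2)$ with no logarithmic loss.

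The proof draws on several known ideas:

- hiding a label by secret sharing [Hir22], and conditional disclosure of secrets [GIKM00];
- subspace designs [GX13];
- the sum-check and GKR protocols [LFKN92, GKR15], with challenges drawn from a random oracle after a commitment [Mic00] and analyzed round by round [CCH+19];
- splitting an assignment into $\sqrt N$ blocks [AIM14, dR21];
- passing from depth to size by parity substitution [ABFKP08, KST23].

## 2. Three tools

Throughout Sections 2 and 3, let
$$b=13k,\qquad T=k^2/32 .$$

### 2.1 A commitment with one bit per block

Call linear maps $C_1,\dots,C_k:\mathbb F_2^N\to\mathbb F_2^b$ a *design* if every subspace $U\subseteq\mathbb F_2^N$ of dimension $d\le k$ satisfies
$$\sum_{j=1}^k\dim(U\cap\ker C_j)\le kd/4. \tag{1}$$

**Lemma 4.** Independent uniformly random linear maps form a design with probability at least $1-2^{1-k^2}$.

*Proof.* Fix $U$ of dimension $1\le d\le k$, and fix $e_1,\dots,e_k\in\{0,\dots,d\}$ with sum greater than $kd/4$. The space $U$ has at most $2^{de_j}$ subspaces of dimension $e_j$, and $C_j$ vanishes on each with probability $2^{-be_j}$. Hence the probability that $\dim(U\cap\ker C_j)=e_j$ for all $j$ is at most
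$$2^{-(b-d)\sum_je_j}\le 2^{-3k^2d}.$$
There are at most $2^{Nd}\le2^{k^2d}$ choices of $U$ and at most $(d+1)^k\le2^{k^2d}$ choices of $(e_j)$. The failure probability is therefore at most $\sum_{d\ge1}2^{-k^2d}\le 2^{1-k^2}$. ∎

Fix a design. For subspaces $V_1,\dots,V_k\subseteq\mathbb F_2^b$, define
$$\mathrm{ag}(z)=|\{j:C_jz\in V_j\}|.$$

**Lemma 5.** If $\sum_j\dim V_j\le T$, then at most $2^{k/8}$ vectors $z$ have $\mathrm{ag}(z)\ge k/2$.

*Proof.* Otherwise there are $d=k/8+1$ linearly independent such vectors $z_1,\dots,z_d$. Let $U$ be their span, and let $n_j$ count the indices $i$ with $C_jz_i\in V_j$. By rank–nullity, $\dim V_j\ge n_j-\dim(U\cap\ker C_j)$. Summing over $j$ and using (1) gives
$$\sum_j\dim V_j\ge dk/2-dk/4>T,$$
a contradiction. ∎

Let $h_1,\dots,h_k:\mathbb F_2^b\to\mathbb F_2$ be independent uniformly random linear functions, and put
$$H(z)=\big(h_1(C_1z),\dots,h_k(C_kz)\big).$$

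Consider a deterministic adaptive player who performs two kinds of operation, in any order and at most $T$ times each:

- a *hash query* $(j,a)$, which returns $h_j(a)$;
- an *announcement* of a string $y\in\mathbb F_2^k$.

At each moment, let $V_j$ be the linear span of the points queried so far at position $j$. Call $z$ *known* at that moment if $\mathrm{ag}(z)\ge3k/4$. A known vector stays known.

**Lemma 6 (binding).** Except with probability $(T+1)2^{-k/8}$, both of the following hold.

- **(B1)** Distinct known vectors have distinct values of $H$.
- **(B2)** If $z$ is known at the end and $H(z)$ is ever announced, then $z$ was already known when $H(z)$ was first announced.

*Proof.* Let $z\ne0$ and $\theta\in\{k/2,3k/4\}$. Initially $\mathrm{ag}(z)\le k/4$, by (1) with $d=1$. Each query raises $\mathrm{ag}(z)$ by at most one. Let $\mathcal E_{z,\theta}$ be the event that $\mathrm{ag}(z)$ reaches $\theta$. Applying Lemma 5 at the end of the game and taking expectations gives
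$$\sum_{z\ne0}\Pr[\mathcal E_{z,\theta}]\le2^{k/8}. \tag{2}$$

Condition on a history ending with the answer to the query at which $\mathrm{ag}(z)$ first equals $\theta$. The $h_j$ remain independent, and each is uniform among the linear functions with the observed restriction to $V_j$. There are $k-\theta\ge k/4$ indices $j$ with $C_jz\notin V_j$, and the corresponding bits of $H(z)$ are independent and uniform. So $H(z)$ equals any string determined by this history with probability at most $2^{-k/4}$.

If (B1) fails for $z'$ and $z''$, then $z=z'+z''$ is nonzero, has $\mathrm{ag}(z)\ge k/2$, and has $H(z)=0$. By (2) with $\theta=k/2$, this has probability at most $2^{k/8}2^{-k/4}$.

The zero vector is always known. So if (B2) fails, then for some $z\neq0$ the string $H(z)$ has already been announced when $\mathrm{ag}(z)$ reaches $3k/4$. By (2) with $\theta=3k/4$, this has probability at most $2^{k/8}\,T\,2^{-k/4}$. ∎

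### 2.2 Reducing satisfaction to an affine claim

Every formula of size $S$ can be converted in polynomial time into an equivalent formula of depth $O(\log S)$ [Spi71]. We may therefore write $\varphi$ as a complete binary tree of NAND gates, of depth $1\le D=O(N^{1/6})$, with literals or constants at the leaves. To make the tree complete, repeatedly replace a shallow leaf $\ell$ by $\mathrm{NAND}(\neg\ell,\neg\ell)$.

Set
$$R=D(D+1)/2,\qquad w=\lfloor k/R\rfloor=\Omega(k^{1/3}),\qquad \mathbb K=\mathbb F_{2^w}.$$

A *message* is a polynomial in $\mathbb K[X]$ of degree at most 3. A *transcript* is a sequence $\pi=(p_1,r_1,\dots,p_t,r_t)$ of messages $p_i$ and challenges $r_i\in\mathbb K$, with $0\le t\le R$. It is *complete* if $t=R$. We write $\pi_i$ for its first $i$ rounds.

The next lemma is the GKR protocol in the form we need.

**Lemma 7.** One can assign a set $Z_\pi\subseteq\mathbb F_2^N$ to each transcript $\pi$, and to each incomplete $\pi$ a test on messages and an *honest message* $p_\pi^z$ for every $z\in\mathbb F_2^N$, so that:

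- **(P1)** $Z_\emptyset$ is the set of satisfying assignments of $\varphi$.
- **(P2)** $p^z_\pi$ passes the test of $\pi$ if and only if $z\in Z_\pi$.
- **(P3)** $z\in Z_{(\pi,p,r)}$ if and only if $p^z_\pi(r)=p(r)$.
- **(P4)** If $\pi$ is complete, $Z_\pi$ is an affine subspace, possibly empty.

The tests, and equations for the subspaces in (P4), are computable in time $2^{O(k)}$.

*Proof.* Index the nodes at depth $i$ by $a\in\{0,1\}^i$, and let $\mathrm{val}_z(a)\in\{0,1\}$ be the value of node $a$ on input $z$. For $u\in\mathbb K^i$ put
$$\mathrm{eq}(u,a)=\prod_{l=1}^i\big(u_la_l+(1-u_l)(1-a_l)\big),\qquad W_i^z(u)=\sum_{a\in\{0,1\}^i}\mathrm{eq}(u,a)\,\mathrm{val}_z(a).$$
The polynomial $W_i^z$ is multilinear and agrees with $\mathrm{val}_z$ on $\{0,1\}^i$.

Each transcript will determine a claim about $z$, and $Z_\pi$ is the set of $z$ for which that claim is true. The initial claim is $W_0^z=1$, which gives (P1).

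The rounds form phases $i=0,\dots,D-1$. Phase $i$ has $i+1$ rounds and starts with a claim about the value of $W_i^z(u)$ at some point $u$. Define
$$G^z(a)=\mathrm{eq}(u,a)\big(1-W^z_{i+1}(a,0)\,W^z_{i+1}(a,1)\big).$$
This polynomial has degree at most 3 in each variable, and $W_i^z(u)=\sum_{a\in\{0,1\}^i}G^z(a)$.

After $l\le i$ rounds of the phase, with challenges $q\in\mathbb K^l$, the claim has the form
$$\sum_{a\in\{0,1\}^{i-l}}G^z(q,a)=v,$$
where $v$ is determined by the transcript. The next round is defined as follows.

- If $l<i$, the honest message is $\sum_{a\in\{0,1\}^{i-l-1}}G^z(q,X,a)$. The test is $p(0)+p(1)=v$.
- If $l=i$, the honest message is $W^z_{i+1}(q,X)$. The test is $\mathrm{eq}(u,q)(1-p(0)p(1))=v$.

In both cases (P2) holds. After message $p$ and challenge $r$, the new claim is $p^z_\pi(r)=p(r)$. This gives (P3), and the new claim has the form required for the next round or phase.

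The final claim specifies $W_D^z(u)$ for some $u$. Each leaf value is an $\mathbb F_2$-affine function of $z$, and $\mathbb K$ has characteristic 2. So this claim is a system of $w$ affine equations over $\mathbb F_2$, computable by summing over the $2^D$ leaves. ∎

### 2.3 Sharing a bit under an affine condition

Let $E\subseteq(\mathbb F_2^b)^k$ be an affine subspace, possibly empty, and let $\beta\in\mathbb F_2$. Let $\mathcal G(E,\beta)$ be the uniform distribution on tuples of affine functions $g_1,\dots,g_k:\mathbb F_2^b\to\mathbb F_2$ such that
$$\sum_jg_j(c_j)=\beta\qquad\text{for all }(c_1,\dots,c_k)\in E .$$
The constant tuple $(\beta,0,\dots,0)$ qualifies, so this distribution exists. It can be sampled exactly by linear algebra.

Write $\mathrm{aff}(A)$ for the affine hull of $A$, with $\mathrm{aff}(\emptyset)=\emptyset$.

**Lemma 8.** Let $A_1,\dots,A_k\subseteq\mathbb F_2^b$, and suppose that $E\cap\prod_j\mathrm{aff}(A_j)=\emptyset$. Then the distribution of $(g_j|_{A_j})_{j\le k}$ under $\mathcal G(E,\beta)$ does not depend on $\beta$.

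*Proof.* It suffices to find affine functions $e_j$ that vanish on $A_j$ and satisfy $\sum_je_j(c_j)=1$ on $E$. Adding $(e_j)$ is then a bijection between the two supports that preserves the restrictions.

If $E$ is empty, take every $e_j=0$. If some $A_j$ is empty, take that $e_j=1$ and the others zero.

Otherwise, $E$ and $P=\prod_j\mathrm{aff}(A_j)$ are disjoint nonempty affine subspaces. Hence some affine function $e$ equals 1 on $E$ and 0 on $P$. Fix $a^*\in P$, and let $e_j(a)$ be the value of $e$ at the point obtained from $a^*$ by replacing block $j$ with $a$. Then $e_j$ vanishes on $A_j$. Since $e$ is affine and $e(a^*)=0$, we have $\sum_je_j(c_j)=e(c)$ for all $c$. ∎

## 3. The tight lower bound

### 3.1 The random table

The reduction chooses $C_1,\dots,C_k$ uniformly at random, once and for all. This is its only random choice. For each complete transcript $\pi$, define the affine subspace
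$$E_\pi=\{(C_1z,\dots,C_kz):z\in Z_\pi\}.$$

To sample a table $x$ with label $\beta$, first choose the following independently and uniformly:

- the bit $\beta$;
- the linear functions $h_1,\dots,h_k$;
- an element $\rho(y,\pi,p)\in\mathbb K$ for every $y\in\mathbb F_2^k$, incomplete transcript $\pi$ and message $p$.

Then, for every $y\in\mathbb F_2^k$ and complete $\pi$, independently draw $g^{y,\pi}\sim\mathcal G(E_\pi,\beta)$.

For a complete $\pi=(p_1,r_1,\dots,p_R,r_R)$, call $(y,\pi)$ *valid* if, for every $t$, the message $p_t$ passes the test of $\pi_{t-1}$ and $r_t=\rho(y,\pi_{t-1},p_t)$.

The table has four kinds of coordinates.

1. **Hash coordinates.** For $j\in[k]$ and $a\in\mathbb F_2^b$, coordinate $(j,a)$ holds $h_j(a)$.
2. **Challenge coordinates.** These hold the $w$ bits of each $\rho(y,\pi,p)$.
3. **Share coordinates.** For each complete $\pi$, coordinate $(y,\pi,j,a)$ holds $g^{y,\pi}_j(a)$ if $(y,\pi)$ is valid and $h_j(a)=y_j$. Otherwise it holds 0.
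4. **Label coordinates.** These are $T+1$ fresh bits, uniform subject to having sum $\beta$.

A round is described by $5w$ bits, and $Rw\le k$. So the table has $O(k2^{19k})$ coordinates. A circuit that samples it exactly, using $O(k2^{19k})$ random bits, can be built in time $2^{O(k)}$.

**Lemma 9 (completeness).** If $\varphi$ is satisfiable, a tree of depth at most $3k$ always computes $\beta$ from $x$.

*Proof.* Fix a satisfying assignment $z$. The tree first reads the $k$ hash coordinates $(j,C_jz)$ and obtains $y=H(z)$.

For $t=1,\dots,R$, it sets $p_t=p^z_{\pi_{t-1}}$ and reads $r_t=\rho(y,\pi_{t-1},p_t)$. This takes $Rw\le k$ queries. By (P1) and (P3), $z\in Z_{\pi_t}$ for every $t$. By (P2), the resulting pair $(y,\pi)$ is valid.

Finally, the tree reads the $k$ share coordinates $(y,\pi,j,C_jz)$. They hold $g_j^{y,\pi}(C_jz)$, and their sum is $\beta$ because $z\in Z_\pi$. ∎

**Lemma 10 (soundness).** Suppose that $\varphi$ is unsatisfiable and that the $C_j$ form a design. Then every tree of depth at most $T$ computes $\beta$ from $x$ with probability at most $\frac12+\eta$, where
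$$\eta=(T+1)2^{-k/8}+3TR\,2^{-w}.$$

*Proof.* Consider a run of the tree. For each valid $(y,\pi)$, let $A_j^{y,\pi}$ be the set of points $a$ such that $h_j(a)=y_j$ and the tree reads the share coordinate $(y,\pi,j,a)$. Call the run *leaky* if some valid $(y,\pi)$ satisfies
$$E_\pi\cap\prod_j\mathrm{aff}(A_j^{y,\pi})\neq\emptyset. \tag{3}$$

**Step 1: runs that are not leaky reveal nothing.** Fix $h$ and $\rho$, which are independent of $\beta$. Whether the run is leaky now depends only on the leaf reached.

Given $\beta$, the probability of reaching a particular leaf is a product of the following factors:

- the indicator that the coordinates determined by $h$ and $\rho$ match the path;
- for each valid $(y,\pi)$, the probability that the functions $g_j^{y,\pi}$ take the required values on the sets $A_j^{y,\pi}$;
- the probability that the at most $T$ label coordinates on the path take the required values.

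The first and last factors do not depend on $\beta$. If the leaf is not leaky, neither do the others, by Lemma 8. Hence
$$\Pr[\text{the output is }\beta\text{ and the run is not leaky}]\le\tfrac12 .$$

It remains to show that the run is leaky with probability at most $\eta$.

**Step 2: simulation by a player.** Now fix $\beta$, all the $g^{y,\pi}$ and the label coordinates. The functions $h$ and $\rho$ remain independent and uniform. Simulate each query of the tree as follows.

- For a hash coordinate $(j,a)$, make the hash query $(j,a)$.
- For a bit of $\rho(y,\pi,p)$, announce $y$ and then look up all of $\rho(y,\pi,p)$.
- For a share coordinate $(y,\pi,j,a)$, announce $y$, then look up $\rho(y,\pi_{t-1},p_t)$ for $t=1,\dots,R$, and then make the hash query $(j,a)$.

In each case the information obtained determines the coordinate. The simulation makes at most $T$ hash queries, $T$ announcements and $TR$ lookups.

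For each fixed $\rho$, the simulation is a deterministic player in the sense of Section 2.1. By Lemma 6, (B1) and (B2) hold except with probability $(T+1)2^{-k/8}$.

Call the first lookup of an entry $r=\rho(y,\pi,p)$ *lucky* if, at that moment, exactly one known vector $z$ has $H(z)=y$, and for this $z$
$$p\ne p^z_\pi\qquad\text{but}\qquad p(r)=p_\pi^z(r).$$
Condition on $h$ and on the history before the lookup. Then $y$, $\pi$, $p$ and $z$ (if it exists) are determined, while $r$ is uniform in $\mathbb K$. Distinct messages agree in at most three points. So the probability that some lookup is lucky is at most $3TR\,2^{-w}$.

**Step 3: otherwise the run is not leaky.** Suppose that (B1) and (B2) hold and that no lookup is lucky. Suppose also that (3) holds for a valid pair $(y,\pi)$. Then some $z\in Z_\pi$ has $C_jz\in\mathrm{aff}(A_j^{y,\pi})$ for every $j$.

Every point of $A_j^{y,\pi}$ was hash-queried at position $j$, so $z$ is known at the end. Moreover, $h_j$ equals $y_j$ on $A_j^{y,\pi}$, and therefore on its affine hull. Thus $H(z)=y$.

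The sets $A_j^{y,\pi}$ are nonempty, so all $R$ challenges of $(y,\pi)$ were looked up. Every lookup with first argument $y$ comes after an announcement of $y$. By (B1) and (B2), at each such lookup $z$ was the unique known vector with hash $y$.

Since $\varphi$ is unsatisfiable, $z\notin Z_{\pi_0}$. But $z\in Z_{\pi_R}$, so there is a round $t$ with $z\notin Z_{\pi_{t-1}}$ and $z\in Z_{\pi_t}$. By validity, $p_t$ passes the test of $\pi_{t-1}$. By (P2), $p^z_{\pi_{t-1}}$ does not, so these two messages differ. By (P3), they agree at $r_t=\rho(y,\pi_{t-1},p_t)$. The first lookup of that entry was therefore lucky, a contradiction. ∎

### 3.2 Proof of Theorem 3

To sample from $\mathcal D$, draw the table $x$ and an independent uniform string $u$ of the same length. Output $(u,u+x)$, padded with zeros to length $n=2^{20k}$. We call $(u_i,u_i+x_i)$ the $i$th *pair*.

Let $f$ be the parity of the $2(T+1)$ variables in the pairs of the label coordinates. Then $f=\beta$ on every sample. Circuits for $f$ and $\mathcal D$ can be built in time $2^{O(k)}$.

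If $\varphi$ is satisfiable, use the tree of Lemma 9 and read both members of a pair for each query. This tree has depth at most $6k$.

Now suppose that $\varphi$ is unsatisfiable. By Lemma 4, the $C_j$ form a design with probability $1-o(1)$. Assume that they do. Take a tree of size $S\le2^{k^2/64}=2^{T/2}$, and truncate it just before it touches a $(T+1)$st distinct pair, with arbitrary outputs at the new leaves.

For each fixed $u$, the truncated tree can be simulated by a tree of depth at most $T$ on $x$. By Lemma 10, it is correct with probability at most $\frac12+\eta$.

For each fixed $x$, a path touching more than $T$ pairs constrains more than $T$ bits of $u$. So it is followed with probability at most $2^{-T}$. By a union bound over the leaves, truncation changes the output with probability at most $S2^{-T}$.

The original tree is therefore correct with probability at most
$$\tfrac12+\eta+2^{-T/2}\le\tfrac12+2^{-\Omega(k^{1/3})}.\qquad∎$$

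### 3.3 Proof of Theorem 1

Suppose that an algorithm solves DT-Construction$(n,\frac12-\gamma)$ in time $\tau\le2^{k^2/64}$. Given $\varphi$, apply Theorem 3 and run the algorithm for $\tau$ steps. Reject if it does not output a tree. Otherwise, estimate the tree's error to within $\gamma/4$, with confidence $0.99$, using $O(\gamma^{-2})$ samples. Accept if the estimate is at most $\frac12-\gamma/2$.

If $\varphi$ is satisfiable, the promise holds because $2^{6k}\le n$. We then accept with probability at least $0.6$.

If $\varphi$ is unsatisfiable, any output tree has size at most $\tau$. Since $\gamma=2^{-O(k^{1/4})}$, Theorem 3 shows that its error exceeds $\frac12-\gamma/4$ with probability $1-o(1)$. We then accept with probability at most $0.1$.

Repeating a constant number of times decides satisfiability in time $\tau^{O(1)}2^{O(\sqrt N)}$.

For (a), take $\tau=n^{c\log n}=2^{400ck^2}$ with $c\le1/25600$. The total time is $2^{O(cN)+O(\sqrt N)}$, which contradicts FETH when $c$ is small enough.

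For (b), assume $\alpha<1$ and take $\tau=n^{(\log n)^{1-\alpha}}=2^{O(k^{2-\alpha})}$. A 3CNF with $m$ distinct clauses has $N\le3m$ variables and size $O(N^3)$. We decide it in time $2^{O(m^{1-\alpha/2})}$, contradicting SH. ∎

## 4. Juntas versus DNFs

This section is independent of Sections 2 and 3, and its notation is new. We prove a gap for Set Cover in the regime where the optimum is logarithmic in the instance size.

We use Dinur's PCP theorem [Din07], combined with the occurrence reduction of [PY91].

> **Quasilinear PCP theorem.** There are constants $0<\epsilon_0\le1$ and $\Delta\ge1$, and a polynomial-time map from 3CNFs with $m$ clauses to 3CNFs $\psi$ with $M\le m\,\mathrm{polylog}(m)$ clauses, such that each variable of $\psi$ occurs in at most $\Delta$ clauses. If the input is satisfiable, so is $\psi$. Otherwise every assignment violates at least $\epsilon_0M$ clauses of $\psi$.

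**Proposition 11.** Let $\psi$ be as above, with $M$ sufficiently large, and put $k=\lceil\sqrt{6\Delta M}\rceil$. In time $2^{O(k)}$ one can construct a Set Cover instance such that:

- if $\psi$ is satisfiable, there is a cover by $2k$ sets;
- otherwise, there is no cover by at most $Q$ sets, where $Q=\Omega(k^2/\log^4k)$.

The universe below consists of unsatisfiable local lists, as in [LZ26, GR26]. We apply this gadget only to polylogarithmically many rows and columns of a dense constraint system, which preserves the gap at large $k$. The soundness proof is a sampling argument in the spirit of [AK02, AIM14].

*Proof.* **Rows and columns.** Assume that every variable occurs in a clause. Split the clauses into $k$ *rows* of at most $2M/k$ clauses each. A row contains the variables of its clauses, of which there are at most $6M/k\le k$.

A variable shares a row with fewer than $6\Delta M/k\le k$ other variables. Greedy coloring therefore partitions the variables into $k$ *columns* so that any row and any column share at most one variable. In particular, each column has at most $k$ variables. A *line* is a row or a column.

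Put $\delta=\epsilon_0/(7\Delta(\Delta+1))$. Call a row *far* from an assignment $x$ if every assignment satisfying its clauses differs from $x$ on at least $\delta k$ of its variables. We claim:

$$\text{If $\psi$ is unsatisfiable, every $x$ has at least $\delta k$ far rows.} \tag{4}$$

Indeed, $x$ violates at most $k$ clauses in any row, and at most $\Delta\delta k$ in a row that is not far. If (4) failed, $x$ would violate fewer than $(\Delta+1)\delta k^2\le\epsilon_0M$ clauses, since $k^2\le7\Delta M$.

**The instance.** Set
$$\lambda=\lceil2\log k\rceil+1,\qquad t=\lceil2\lambda/\delta\rceil,\qquad r=\lceil(8t/\delta)\ln k\rceil+1,$$
$$L=\lfloor k/r^2\rfloor,\qquad Q=\lfloor\delta kL/4\rfloor .$$
Then $r=\Theta(\log^2k)$ and $Q=\Omega(k^2/\log^4k)$.

A *label* of a row is an assignment to its variables that satisfies its clauses. A label of a column is any assignment to its variables. There is one set for each label of each line, so there are at most $2k2^k$ sets.

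Consider triples $(I,J,\Lambda)$ of the following form.

- $I$ is a set of at most $r$ rows, and $J$ is a set of at most $r$ columns. Let $X$ be the set of variables lying in both a row of $I$ and a column of $J$. Each line $\ell\in I\cup J$ contains at most $r$ variables of $X$.
- For each $\ell\in I\cup J$, $\Lambda_\ell$ is a set of at most $L$ assignments to the variables of $X$ in $\ell$.

The triple belongs to the universe $U$ if no assignment to $X$ restricts to a member of $\Lambda_\ell$ for every $\ell\in I\cup J$. A label of a line $\ell$ *covers* the triple if $\ell\in I\cup J$ and the label's restriction to $X$ is not in $\Lambda_\ell$.

There are at most $(k+1)^{2r}(2^r+1)^{2rL}=2^{O(k)}$ triples. Membership in $U$ can be decided by trying the at most $2^{r^2}$ assignments to $X$. So the construction takes time $2^{O(k)}$.

**Completeness.** A satisfying assignment induces one label per line. These $2k$ labels cover $U$, by the definition of $U$.

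**Soundness.** Let $\psi$ be unsatisfiable, and let $\mathcal F$ be a family of at most $Q$ labels. Call a line *light* if at most $L$ of its labels lie in $\mathcal F$. At most $\delta k/4$ lines are not light.

Let $\sigma$ be a sequence of at most $t$ row labels from $\mathcal F$. There are at most $(Q+1)^t\le k^{2t}$ such sequences. For each one, make the following definitions.

- $B_j(\sigma)$ is the set of labels of column $j$ in $\mathcal F$ that are consistent with every member of $\sigma$.
- Column $j$ is *dead* for $\sigma$ if $B_j(\sigma)=\emptyset$.
- The assignment $x^\sigma$ gives each variable of column $j$ its majority value in $B_j(\sigma)$. Ties, including the empty case, are resolved as 0.

Any family of at most $k^{2t}$ subsets of $[k]$, each of size at least $\delta k/4$, has a hitting set of size at most $r$ inside its union. This is because $r$ random elements miss a given subset with probability at most $e^{-\delta r/4}<k^{-2t}$. Using (4), we can therefore choose:

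- a set $I$ of at most $r$ light rows that contains a row far from $x^\sigma$, for every $\sigma$;
- a set $J$ of at most $r$ light columns that contains a column dead for $\sigma$, for every $\sigma$ with at least $\delta k/2$ dead columns.

For $\ell\in I\cup J$, let $\Lambda_\ell$ consist of the restrictions to $X$ of the labels of $\ell$ in $\mathcal F$. No member of $\mathcal F$ covers $(I,J,\Lambda)$. It remains to show that this triple lies in $U$.

Suppose it does not. Then there are labels $a_\ell\in\mathcal F$, one for each $\ell\in I\cup J$, such that every chosen row label is consistent with every chosen column label. Start from the empty sequence $\sigma$, and repeat the following step $t$ times: choose $i\in I$ far from the current $x^\sigma$, and append $a_i$ to $\sigma$.

At each step, $a_i$ disagrees with $x^\sigma$ on at least $\delta k$ variables, and these lie in distinct columns. Say that these columns are *hit*. When column $j$ is hit, $|B_j(\sigma)|$ falls to at most half its previous value. Initially $|B_j|\le k^2$, so a column hit $\lambda$ times is dead.

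There are at least $t\delta k$ hits in total. Columns that are not dead at the end receive at most $\lambda k$ of them, and each column receives at most $t$. The final number of dead columns is thus at least
$$(t\delta k-\lambda k)/t\ge\delta k/2 .$$
So some $j\in J$ is dead. But $a_j\in B_j(\sigma)$, a contradiction. ∎

### Proof of Theorem 2

We apply the construction of [KST23] to Proposition 11 and include a short analysis.

If some element of $U$ lies in no set, then $\psi$ is unsatisfiable and we reject. Otherwise, duplicate elements until $|U|$ is a power of two. For $e\in U$, let $x^e\neq0$ be the indicator vector of the sets containing $e$.

Let $x=0$ with probability $1/2$, and otherwise let $x=x^e$ for a uniform $e\in U$. The distribution $\mathcal D$ outputs $(u,u+x)$ for a uniform string $u$, so there is one pair of variables per set. Let $f=1$ exactly when the two halves are equal. Pad with zeros to $n=2^{Ck}$ variables, where the constant $C\ge4$ is large enough that $n\ge32|U|$. Both $f$ and $\mathcal D$ have circuits of size $\mathrm{poly}(n)$.

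If $\psi$ is satisfiable, take a cover by $2k$ sets. On the support of $\mathcal D$, we have $f=1$ exactly when each of the corresponding $2k$ pairs consists of equal bits. This is a $4k$-junta, and $4k\le\log n$.

Suppose that $\psi$ is unsatisfiable. We claim that every DNF with at most $2^{Q-2}$ terms has error at least $1/(8|U|)\ge4/n$. We may assume that its error is below $1/8$. It then accepts $(u,u)$ with probability at least $3/4$.

The terms touching more than $Q$ pairs accept $(u,u)$ with total probability at most $2^{Q-2}2^{-Q}=1/4$. Assign each remaining term to an element of $U$ that lies in none of the sets whose pairs it touches. Such an element exists by Proposition 11.

Let $p_e$ be the probability that some term assigned to $e$ accepts $(u,u)$. Then $\sum_ep_e\ge1/2$. A term assigned to $e$ takes the same value on $(u,u)$ and on $(u,u+x^e)$, and $f$ is 0 on the latter. The error is therefore at least
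$$\sum_{e\in U}\frac{p_e}{2|U|}\ge\frac1{4|U|},$$
which proves the claim.

Finally, suppose that an algorithm runs in time $\tau=n^{(\log n)^{1-\alpha}}=2^{O(k^{2-\alpha})}$, where we may assume $\alpha<1$. For large $k$ we have $\tau\le2^{Q-2}$. Run it for $\tau$ steps, and reject if it does not output a DNF. Otherwise, use $\mathrm{poly}(n)$ samples to distinguish error at most $1/n$ from error at least $4/n$. Since $k\le\sqrt m\,\mathrm{polylog}(m)$, this decides 3SAT in time $2^{m^{1-\alpha/2}\mathrm{polylog}(m)}$, contradicting SH. ∎
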